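\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\def\ind{\mathbf 1}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\bP{\mathbf P}
\def\bE{\mathbf E}
\def\cK{\mathcal K}
\def\cG{\mathcal G}
\newcommand{\ii}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{The Critical Volume Growth for Coalescence of Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Which graphs force the geodesics of first passage percolation to coalesce? We show that a bound on volume is enough, with no planarity, symmetry or curvature, and we determine the critical bound. On every bounded degree graph with $N$ vertices, geodesics from neighbouring vertices to a common target merge within $\exp((\log N)^{1/2+o(1)})$ steps with high probability. On some graphs they need that many. For infinite graphs the critical volume growth is $\exp((\log r)^{2+o(1)})$. Below it geodesics coalesce, uniformly in the target, on every graph. Just above it there is a graph on which they do not. The main estimate also holds for exponential last passage percolation on every acyclic directed graph, and in both models it allows arbitrary deterministic defects.
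\end{abstract}

\tableofcontents

\section{Introduction}

Newman \cite{New95} and Licea and Newman \cite{LN96} made coalescence a basic tool in planar first passage percolation, and the planar theory is now extensive. Coalescing families of geodesics were constructed and analysed in \cite{DH14,AH16}, and quantitative bounds were proved in \cite{DEP24}. The recent preprints \cite{OAI26,JRS26} address bigeodesics and exceptional directions for general weights.

Solvable models give sharper answers. For exponential last passage percolation on $\Z^2$, Basu, Sarkar and Sly \cite{BSS19} proved that geodesics started $k^{2/3}$ apart merge at distance of order $k$. For semi-infinite geodesics they obtained the tail $R^{-2/3}$, matching a lower bound of Pimentel \cite{Pim16}. Refinements appear in \cite{Zha20,SS20}, and exact formulae in the scaling limit in \cite{Zha26,GQX26}.

These works rely on the fact that planar paths cannot cross without meeting. Coalescence is also known in hyperbolic groups \cite{BM22}, where negative curvature brings geodesics together. Without either mechanism even the expected answer has been uncertain. Ahlberg \cite[Section 2.5]{Ahl20} describes the construction of coalescing families in $\Z^3$ as a major open problem, and records the suggestion that coalescence fails in high dimension. Alexander \cite{Ale23} proves, under hypotheses on curvature and fluctuations, that geodesics in $\Z^d$ gather into sparse bundles, and asks whether this forces them to coalesce.

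We study the question on arbitrary graphs. The outcome is a volume criterion which is optimal up to iterated logarithms in the exponent. Polynomial growth of any degree lies well inside the coalescing range.

\subsection{Model definition and main results}

Let $G$ be a locally finite directed graph. An undirected graph is regarded as having both orientations of each edge. Paths are directed and self-avoiding. Give the vertex $v$ the weight $\xi_v=a_v+\zeta_v$, where the $\zeta_v$ are i.i.d.\ and the \emph{defects} $a_v$ are deterministic. We consider two models.
\begin{itemize}
\item[(L)] \emph{Last passage percolation.} The graph is acyclic, with finitely many paths between any two vertices. The $\zeta_v$ are $\mathrm{Exp}(1)$ and the $a_v$ are arbitrary.
\item[(F)] \emph{First passage percolation.} Out-degrees are at most $\Delta$, where $\Delta\ge2$. The $\zeta_v$ are negative and have a density, and $a_v\le0$. The usual passage time of $v$ is $-\xi_v$.
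\end{itemize}
The weight of a path is the sum of the weights of its vertices. If $z$ can be reached from $x$, let $T_{x,z}$ be the largest weight of a path from $x$ to $z$. Almost surely it is attained by a unique path, the geodesic $\Gamma_{x,z}$. Let $B(x,n)$ be the set of vertices that can be reached from $x$ in at most $n$ steps.

\subsubsection{Coalescence of finite geodesics}

Suppose $z$ can be reached from both $x$ and $y$. Once $\Gamma_{x,z}$ and $\Gamma_{y,z}$ meet, they agree. Let $D(x,y;z)$ be the number of steps that $\Gamma_{x,z}$ takes before they meet.

\begin{maintheorem}\label{t:upper}
In either model, let $n\ge3$ and $N\ge\max\{2,|B(x,n)\cup B(y,n)|\}$. For every interval $J$ of length one,
\[
\P\big(D(x,y;z)>n,\ T_{x,z}-T_{y,z}\in J\big)\le C\left(\frac{\log N\,\log\log n}{(\log n)^2}\right)^{1/3}.
\]
The constant $C$ is absolute in (L). In (F) it depends only on $\Delta$ and the law of $\zeta_v$.
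\end{maintheorem}

The restriction on $T_{x,z}-T_{y,z}$ is needed because $x$ and $y$ are arbitrary. It is harmless for nearby points. Take (F) without defects on an undirected graph with $N\ge16$ vertices, and let $x,y$ be neighbours. Then $|T_{x,z}-T_{y,z}|\le\max\{|\zeta_x|,|\zeta_y|\}$, and so for all $R,A\ge1$,
\[
\P\Big(D(x,y;z)>e^{R\sqrt{\log N\log\log N}}\Big)\le CAR^{-2/3}+2\P(|\zeta_x|>A).
\]
The second result shows that the square root of $\log N$ is correct.

\begin{maintheorem}\label{t:lower}
Fix a weight law in (F) and take no defects. There is $c>0$ such that for all large $N$ there is an undirected graph with at most $N$ vertices and degrees at most three, containing neighbours $x,y$ and a vertex $z$, for which
\[
\P\Big(D(x,y;z)>e^{c\sqrt{\log N/\log\log N}},\ |T_{x,z}-T_{y,z}|\le1\Big)\ge c.
\]
The same inequality holds in (L) for suitable vertices of an acyclic graph of this size.
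\end{maintheorem}

\subsubsection{Infinite graphs and semi-infinite geodesics}

A semi-infinite geodesic is an infinite path all of whose finite segments are geodesics.

\begin{maintheorem}\label{t:growth}
Consider (F), without defects, on infinite connected undirected graphs of bounded degree.
\begin{enumerate}
\item[(i)] Suppose that for some vertex $o$,
\[
\liminf_{r\to\infty}\frac{\log|B(o,r)|\,\log\log r}{(\log r)^2}=0.
\]
Then $\sup_z\P(D(x,y;z)>n)\to0$ as $n\to\infty$, for all $x,y$. Moreover, almost surely there is a family of semi-infinite geodesics, one from each vertex, any two of which coalesce.
\item[(ii)] Let the passage times be uniform on $[1,2]$. There is a graph with neighbours $x,y$ and distinct vertices $z_1,z_2,\dots$ such that
\[
\log|B(x,r)|\le C(\log r)^2\log\log r\quad(r\ge3),
\qquad
\inf_k\P\big(\Gamma_{x,z_k}\cap\Gamma_{y,z_k}=\{z_k\}\big)>0.
\]
\end{enumerate}
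\end{maintheorem}

Part (i) covers $\Z^d$, Cayley graphs of nilpotent groups, and all their infinite connected subgraphs. No moment assumption is made. It also applies to edge weights, by using Theorem \ref{t:upper} on the line graph with auxiliary vertices for $x,y,z$. For the model of \cite{BSS19} in higher dimensions we obtain the following.

\begin{corollary}\label{c:lattice}
Consider (L) without defects on $\Z^d$, with the $d$ positive coordinate steps. Fix $x,y$ and $\kappa>0$. Then $\P(D(x,y;z)>n)\to0$ as $n\to\infty$, uniformly over $z\succeq x,y$ with $\min_i z_i\ge\kappa|z|_1$.
\end{corollary}

We leave two questions open. The iterated logarithms separating the positive and negative results are not resolved. Also, Theorem \ref{t:upper} identifies the worst possible scale of coalescence, but we do not expect its tail bound to be optimal, and it does not determine a coalescence exponent on $\Z^d$.

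\subsection{Inputs from earlier work}

The proofs are self-contained, but several devices are borrowed. The path counting in Section \ref{s:weights} is standard; see Kesten \cite{Kes86}. Modifying weights along a geodesic goes back to van den Berg and Kesten \cite{BK93}. Lemma \ref{l:smooth} is a truncated form of the exchangeable pair bound in \cite{Cha07}. The telescoping of maxima in Section \ref{s:key} is the argument of Dekking and Host \cite{DH91}, which was applied to first passage times in \cite{BZ12}. The examples are bounded degree versions of the hierarchical lattices of \cite{DG89}.

\subsection{Outline of the proof of Theorem \ref{t:upper}}

Condition on the geodesic and on the weights away from it. The weights of its first $n$ vertices then have a product law restricted by lower bounds on sums over intervals. If coalescence fails, the bound for a very long interval is nearly tight.

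Let $\varphi_t$ be the logarithm of the suitably normalised probability that the path is optimal, given only its first $t$ weights. Then $\varphi_t\le0$. A path made of two geodesics is determined by the vertex where they join, and this gives $\E\varphi_t\ge-\log N-1$. Apart from a routine union bound, this is the only use of volume.

Now move a unit of weight from one vertex of the path to another at distance $s$. The move nearly preserves the law. The error is essentially the probability $\delta$ that the shortest tight interval through a vertex has length about $s$. Among $\log n$ scales, most have $\delta$ of order at most $1/\log n$, up to an iterated logarithm. If long tight intervals are likely, the move changes $\varphi$ between the two vertices by a definite amount. So $\varphi$ must oscillate by about $1/\delta$ at scale $s$. The oscillations at different scales add up to about $(\log n)^2$, which is impossible if this is much larger than $\log N$.

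\subsection{Notations}

We write $\ii{a,b}=[a,b]\cap\Z$, and $e_i$ for the coordinate vectors. The length of a discrete interval is its cardinality. An average over a finite set is denoted by $\avg$, and $\bar f_U=\avg_{i\in U}f_i$. We put $\psi(t)=\max\{-1,\min\{1,t\}\}$. The positive constants $c,C$ may change from line to line and may depend on $\Delta$ and on the weight law.

\subsection{Organisation of the paper}

Section \ref{s:weights} describes the weights along a geodesic. Section \ref{s:coal} derives the positive results from the key Proposition \ref{p:key}, which is proved in Section \ref{s:key}. Section \ref{s:opt} contains the examples and can be read independently.

\section{The weights along a geodesic}\label{s:weights}

Fix vertices $o,z$ with $z$ reachable from $o$. Write $\Gamma=\Gamma_{o,z}=(\gamma_0,\dots,\gamma_m)$ and $N=|B(o,n)|$. In this section and in the proofs of Propositions \ref{p:key} and \ref{p:rival}, we assume that $n$ is larger than a suitable constant and that
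\begin{equation}\label{e:range}
\log n\le\log N\le(\log n)^2 .
\end{equation}
We write $\bP$ and $\bE$ for probability and expectation \emph{restricted} to the event $\{m>n\}$, without normalisation.

\subsection{Discretising the weights}

We represent
\[
\zeta_v=\zeta_v^\circ+b\eta_v,
\]
where $b>0$ is a constant and $\eta_v$ is an integer. Given a pair $(\zeta_v^\circ,m_v)$, the variable $\eta_v$ takes the value $j\in\ii{0,m_v}$ with probability proportional to $\theta^j$. The triples $(\zeta^\circ_v,m_v,\eta_v)$ are i.i.d. Call $v$ \emph{saturated} if $\eta_v=m_v$.

In (L), take the integer and fractional parts of $\zeta_v$. Then $b=1$, $\theta=e^{-1}$, $m_v=\infty$, and no vertex is saturated.

In (F) we take $\theta=1$. Let $f$ be the density of $\zeta_v$, chosen to vanish on $[0,\infty)$, and let $M$ be a large integer. Partition $\R$ into the progressions $\{u,u+b,\dots,u+Mb\}$ with $u\in[0,b)+(M+1)b\Z$. On each progression replace $f$ by its minimum there, obtaining $f_*\le f$. Then
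\[
\|f-f_*\|_1\le\sum_{|j|\le M}\|f-f(\cdot+jb)\|_1\longrightarrow0\qquad(b\to0).
\]
On the component $f_*$ let $m_v=M$ and let $\zeta_v^\circ$ be the first point of the progression. On the component $f-f_*$ let $m_v=0$. Every allowed value of $\eta_v$ gives a negative weight. Choose $M$ and then $b$ so that the probability $p$ of saturation satisfies $2\Delta\sqrt p\le e^{-1}$.

From now on $\eta_i=\eta_{\gamma_i}$ and $m_i=m_{\gamma_i}$ for $i\in\ii{1,n}$. Put $\eta=(\eta_1,\dots,\eta_n)$, $\eta(I)=\sum_{i\in I}\eta_i$ and $\alpha_i=\ind\{\eta_i<m_i\}$. Let $r_0=\lceil2(\log n)^2\rceil$. Let $\cG$ be the event that $\bar\alpha_I\ge1/2$ for every interval $I\subseteq\ii{1,n}$ of length at least $r_0$. It always holds in (L). In (F), a union bound over paths starting in $B(o,n)$ gives
\begin{equation}\label{e:good}
\bP(\cG^c)\le N\sum_{r\ge r_0}(2\Delta\sqrt p)^r\le1/n .
\end{equation}

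\subsection{Interval constraints}

Let $\pi=(\pi_0,\dots,\pi_k)$ be a path from $o$ to $z$ with $k>n$. Freeze all variables except $\eta_{\pi_1},\dots,\eta_{\pi_n}$, and let $\nu$ be the product law of these $n$ variables. Let $\cK(\pi)$ be the set of their allowed values for which $\pi$ has maximal weight.

\begin{lemma}\label{l:interval}
If $\cK(\pi)$ is nonempty, there are integers $c_I\ge0$, depending only on $\pi$ and the frozen variables, such that
\[
\cK(\pi)=\Big\{\eta\in\prod_{i=1}^n\ii{0,m_{\pi_i}}:\ \eta(I)\ge c_I\text{ for every interval }I\subseteq\ii{1,n}\Big\}.
\]
In particular $\cK(\pi)$ is an increasing set.
\end{lemma}

\begin{proof}
Let $S_j$ be the weight of $(\pi_0,\dots,\pi_j)$. A \emph{detour} from $i$ to $j$ is a path from $\pi_i$ to $\pi_j$ with no interior vertex on $\pi$. Its \emph{deficit} is $S_j-S_i$ minus the weight of the detour without its first vertex. Every path from $o$ to $z$ is a concatenation of detours, and its weight is $S_k$ minus the sum of their deficits.

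A detour with $j<i$ occurs only in (F), and has positive deficit because weights are negative. A detour with $j>i$ and negative deficit improves $\pi$. Hence $\pi$ is maximal exactly when all detours with $j>i$ have nonnegative deficit. Such a deficit equals $b\eta(\ii{i+1,j-1}\cap\ii{1,n})$ plus a frozen quantity.
\end{proof}

Condition on $\Gamma$ and on the corresponding frozen variables, and write $\cK=\cK(\Gamma)$. By uniqueness of geodesics, the conditional law of $\eta$ is
\[
\mu(\eta)\propto\theta^{\eta_1+\dots+\eta_n}\ind\{\eta\in\cK\}.
\]
We write $\mu[\cdot]$ for its expectation. Call $I$ \emph{tight} if $\eta(I)=c_I$. Let $L_i$ be the length of the shortest tight interval containing $i$, with $L_i=\infty$ if there is none. For $\eta\in\cK$,
\begin{equation}\label{e:remove}
\eta-e_i\in\cK\iff L_i=\infty,\qquad\qquad \eta+e_i\in\cK\iff\alpha_i=1 .
\end{equation}
Whether $L_i>r$ depends only on the coordinates within distance $r$ of $i$.

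\subsection{A potential of bounded range}

For $t\in\ii{1,n}$, let $\cK_{\le t}$ and $\cK_{>t}$ be the projections of $\cK$ on the first $t$ and the last $n-t$ coordinates. Define
\[
W_t(\eta)=\nu\{\eta'_{>t}:(\eta_{\le t},\eta'_{>t})\in\cK\},
\qquad
\varphi_t(\eta)=\log\frac{W_t(\eta)}{\nu(\cK_{>t})}\le0 .
\]

\begin{lemma}\label{l:range}
For every $t$ we have $\bE[-\varphi_t]\le\log N+1$.
\end{lemma}

\begin{proof}
Summing first over $\eta_{>t}$ gives $\sum_{\eta\in\cK}\nu(\eta)e^{-\varphi_t(\eta)}=\nu(\cK_{\le t})\nu(\cK_{>t})$. Thus $\bE e^{-\varphi_t}$ is the expected number of paths $\pi$ whose variables satisfy
\[
\eta_{\le t}\in\cK(\pi)_{\le t}\qquad\text{and}\qquad\eta_{>t}\in\cK(\pi)_{>t}.
\]
Consider such a path. There is $\eta'_{>t}$ with $(\eta_{\le t},\eta'_{>t})\in\cK(\pi)$. Since the set is increasing, we may take $\eta'_{>t}\ge\eta_{>t}$. In this raised environment $\pi$ is maximal, and hence so is its segment from $o$ to $\pi_t$. Lowering weights outside a maximal path keeps it maximal. So that segment is the geodesic from $o$ to $\pi_t$ in the actual environment.

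In the same way the segment from $\pi_t$ to $z$ is a geodesic. Here the weight of $\pi_t$ may be lowered as well, but it is common to all competitors. Therefore $\pi$ is determined by $\pi_t\in B(o,n)$, and $\bE e^{-\varphi_t}\le N$. Finally, $-\varphi_t\le\log N+e^{-\varphi_t}/N$.
\end{proof}

The next lemma says that tight intervals give the potential a slope. Put
\[
g_t^u=\mu(L_u<\infty\mid\eta_{\le t}).
\]

\begin{lemma}\label{l:slope}
Let $u<v$, and suppose that $\eta$ and $\eta'=\eta-e_u+e_v$ both lie in $\cK$. Then $\varphi_t(\eta')=\varphi_t(\eta)$ for $t<u$, and
\[
\varphi_t(\eta)-\varphi_t(\eta')\ge g_t^u(\eta)\qquad(u\le t<v).
\]
Also, $\mu(L_u<\infty,\ \min_tg^u_t<\kappa)\le\kappa$ for every $\kappa>0$.
\end{lemma}

\begin{proof}
The function $\varphi_t$ depends only on $\eta_{\le t}$. For $u\le t<v$, monotonicity and \eqref{e:remove} give
\[
W_t(\eta')/W_t(\eta)=\mu(\eta-e_u\in\cK\mid\eta_{\le t})=1-g_t^u.
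\]
Take logarithms. For the last statement, decompose according to the first $t$ with $g^u_t<\kappa$, and condition on $\eta_{\le t}$.
\end{proof}

We shall use the following elementary estimate twice.

\begin{lemma}\label{l:smooth}
Let $Z,Z^\circ$ be bounded and $\rho>0$. If $\mu[Z\psi(AZ^\circ)]\le A\rho$ for all $A>0$, then
\[
\mu|Z|\le2\mu|Z-Z^\circ|+2\sqrt\rho .
\]
\end{lemma}

\begin{proof}
We have $|Z^\circ|\le A^{-1}+Z^\circ\psi(AZ^\circ)$. Hence $|Z|\le2|Z-Z^\circ|+A^{-1}+Z\psi(AZ^\circ)$. Take $A=\rho^{-1/2}$.
\end{proof}

\section{Coalescence of geodesics}\label{s:coal}

Put
\[
\varepsilon_*=\left(\frac{\log N\,\log\log n}{(\log n)^2}\right)^{1/3}.
\]
The main step is to show that a vertex is rarely held in place by long intervals alone.

\begin{proposition}\label{p:key}
We have $\displaystyle\varepsilon:=\frac1n\sum_{i=1}^n\bP(\sqrt n<L_i<\infty)\le C\varepsilon_*$.
\end{proposition}

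The proof is in Section \ref{s:key}. We first draw the consequences.

\begin{proposition}\label{p:rival}
For $n\ge3$, the probability that $m>n$ and some path from $o$ to $z$ of weight at least $T_{o,z}-3$ avoids $\gamma_1,\dots,\gamma_n$ is at most $C\varepsilon_*$.
\end{proposition}

\begin{proof}
The event is empty if $N<n$. Otherwise the bound is trivial if $n$ is bounded or $\log N>(\log n)^2$. So we may assume \eqref{e:range}.

Let $\sigma=\eta(\ii{1,n})-c_{\ii{1,n}}$, a nonnegative integer. The first detour of a path as in the statement goes from $0$ to an index above $n$. Its deficit is at most $3$, because all deficits are nonnegative. Hence $\sigma\le3/b$ on our event.

Let $R$ be the fraction of $i\in\ii{1,n}$ with $L_i=\infty$, and let $Z=R-\theta\bar\alpha_{\ii{1,n}}$. By \eqref{e:remove}, for bounded $g$,
\begin{equation}\label{e:raise}
\mu[g\ind\{L_i=\infty\}]=\theta\mu[\alpha_i\,g(\eta+e_i)].
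\end{equation}
It follows that $\mu[Zg]=\theta\avg_i\mu[\alpha_i(g(\eta+e_i)-g(\eta))]$. Define $Z^\circ$ like $Z$, with the condition $L_i>\sqrt n$ in place of $L_i=\infty$. Raising one coordinate changes $Z^\circ$ by at most $C/\sqrt n$, and $\bE|Z-Z^\circ|=\varepsilon$. Lemma \ref{l:smooth} and Proposition \ref{p:key} give
\[
\bE|Z|\le2\varepsilon+Cn^{-1/4}\le C\varepsilon_*.
\]
On $\cG\cap\{R<\theta/4\}$ we have $|Z|\ge\theta/4$. So $\bP(R<\theta/4)\le C\varepsilon_*$, by \eqref{e:good}.

If $\sigma=0$ then $R=0$, and therefore $\bP(\sigma=0)\le C\varepsilon_*$. For $j\ge1$, \eqref{e:raise} gives $\bE[R;\sigma=j]\le\theta\bP(\sigma=j-1)$. Consequently
\[
\bP(\sigma=j)\le4\bP(\sigma=j-1)+C\varepsilon_* .
\]
Iterate up to $j=\lfloor3/b\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
Let $J=[a,a+1]$. Add three new vertices and the directed edges $o\to x'\to x$ and $o\to y'\to y$. Choose their defects so that $a_{x'}-a_{y'}=1-a$, which is possible in both models. Independently of the original weights, $|\zeta_{x'}-\zeta_{y'}|<1$ with probability $c>0$.

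If this event and the event of the theorem both occur, then
\[
0<(\xi_{x'}+T_{x,z})-(\xi_{y'}+T_{y,z})<3.
\]
The geodesic from $o$ is then $(o,x',\Gamma_{x,z})$, and $(o,y',\Gamma_{y,z})$ is a path as in Proposition \ref{p:rival}. Since $|B(o,n)|\le N+3$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:growth}(i)]
The difference $|T_{x,z}-T_{y,z}|$ is at most the passage time of a fixed path between $x$ and $y$. So it is tight, uniformly in $z$. Both $B(x,n)$ and $B(y,n)$ lie in $B(o,n+n_0)$ for some fixed $n_0$. Thus the bound of Theorem \ref{t:upper} tends to zero along a sequence of $n$. Cover a large interval by unit intervals, and use monotonicity of $\P(D>n)$ in $n$. This proves the first assertion.

Fix $\delta>0$ and enumerate the ordered pairs of vertices as $(x_j,y_j)$, $j\ge1$. Choose $n_j$ with $\sup_z\P(D(x_j,y_j;z)>n_j)\le\delta2^{-j}$, and take distinct vertices $z_k$. By Fatou's lemma, with probability at least $1-\delta$ there are infinitely many $k$ such that $D(x_j,y_j;z_k)\le n_j$ for all $j$. Along a further subsequence, the first step of $\Gamma_{v,z_k}$ is eventually constant for every $v$. Following these steps gives a semi-infinite geodesic from each vertex. Any two of them meet, because the meeting times along both paths were bounded, and they agree afterwards. Let $\delta\to0$.
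\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lattice}]
By Theorem \ref{t:upper} it suffices to show that $T_{x,z}-T_{y,z}$ is tight. Join $x$ and $y$ to their coordinatewise maximum by directed paths. It is then enough to bound the mean of $T_{v,z}-T_{v+e_i,z}\ge0$ for fixed $v$ with $v+e_i\preceq z$.

Delete a uniformly chosen one of the $z_i-v_i+1$ hyperplanes orthogonal to $e_i$ from the box with corners $v,z$, and close the gap. The remaining vertices of $\Gamma_{v,z}$ lie on a directed path in the smaller box, whose weights are i.i.d.\ and positive. Hence
\[
\E T_{v,z}-\E T_{v+e_i,z}\le\frac{\E T_{v,z}}{z_i-v_i+1}.
\]
A union bound over paths gives $\E T_{v,z}\le C_d(1+|z-v|_1)$. So the right side is bounded in the given cone.
\end{proof}

\section{Exchanging weight along the geodesic}\label{s:key}

This section proves Proposition \ref{p:key}. Let $\Lambda=\lceil(\log n)^6\rceil$. The \emph{scales} are the powers of four in $[n^{1/8},n^{1/4}]$. Their number is of order $\log n$. For a scale $s$ put
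\[
\delta_s=(\log n)^{-2}+\frac1n\sum_{i=1}^n\bP(s/\Lambda<L_i\le\Lambda s).
\]
A given value of $L_i$ is counted at no more than $C\log\Lambda$ scales. Therefore
\begin{equation}\label{e:sumdelta}
\sum_s\delta_s\le C\log\log n .
\end{equation}

\subsection{Endpoints of long tight intervals}

Call $i$ \emph{exceptional} at scale $s$ if $L_i>s/\Lambda$ and some tight interval containing $i$ has an endpoint within distance $4s$ of $i$. Let $\chi_i$ be the indicator of this event.

\begin{lemma}\label{l:except}
At every scale, $\frac1n\sum_i\bE\chi_i\le C\delta_s$.
\end{lemma}

\begin{proof}
Fix $q\in\ii{1,n}$, and let $E_q$ be the set of right endpoints of tight intervals containing $q$. We claim that
\begin{equation}\label{e:ends}
\mu[|E_q|;\cG]\le4r_0^2 .
\end{equation}
Take $\eta\in\cK\cap\cG$ and $j\in E_q$ with $j\le n-r_0$. Let $u\le j+r_0$ be the first unsaturated index after $j$, and map $(\eta,j)$ to $\eta'=\eta+e_u\in\cK$. Then $E_q(\eta')=E_q(\eta)\cap\ii{1,u-1}$. So $j_*=\max E_q(\eta')$ satisfies $j\le j_*<u\le j+r_0$. Given $\eta'$, there are thus at most $r_0$ choices for each of $j$ and $u$. Since $\mu(\eta)=\mu(\eta')/\theta$, the left side of \eqref{e:ends} is at most $r_0+r_0^2/\theta\le4r_0^2$. The same bound holds for left endpoints.

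Indices with $s/\Lambda<L_i\le\Lambda s$ contribute at most $\delta_s$ to the average. If $i$ is exceptional and $L_i>\Lambda s$, the tight interval in the definition contains a multiple $q$ of $\Lambda s$. There are at most $n/(\Lambda s)$ such $q$, and each endpoint accounts for at most $9s$ indices. By \eqref{e:ends} and \eqref{e:good}, these indices contribute at most $Cr_0^2/\Lambda+1/n\le C(\log n)^{-2}$.
\end{proof}

\subsection{The exchange move}

Let $Q\subseteq\ii{1,n}$ be an interval of length $4s$. Call its consecutive quarters $Q^-,U,Q^+,V$. For distinct indices $i,j$ let
\[
F_{i\to j}=\ind\{\eta-e_i+e_j\in\cK\},
\qquad
Z_Q=\avg_{u\in U,\,v\in V}(F_{u\to v}-F_{v\to u}).
\]
Moving a unit does not change the sum of the coordinates, so it preserves the mass of a configuration under $\mu$. Therefore, for bounded $g$,
\begin{equation}\label{e:exchange}
\mu[Z_Qg]=\avg_{u\in U,\,v\in V}\mu\big[F_{u\to v}\,\big(g(\eta)-g(\eta-e_u+e_v)\big)\big].
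\end{equation}

Put $\beta_i=\ind\{L_i>s/\Lambda\}$. The move from $u$ to $v$ is allowed exactly when $v$ is unsaturated and every tight interval containing $u$ also contains $v$. The latter condition implies $\beta_u=1$. Conversely, it holds when $\beta_u=1$ and $\chi_u=0$. So
\begin{equation}\label{e:local}
\alpha_v\beta_u(1-\chi_u)\le F_{u\to v}\le\alpha_v\beta_u ,
\end{equation}
and the same holds with $u$ and $v$ interchanged.

\begin{lemma}\label{l:drift}
We have $\mu|Z_Q|\le2\mu[\bar\chi_U+\bar\chi_V]+C\Lambda^{-1/2}$.
\end{lemma}

\begin{proof}
Let $Z^\circ=\bar\alpha_V\bar\beta_U-\bar\alpha_U\bar\beta_V$. By \eqref{e:local}, $|Z_Q-Z^\circ|\le\bar\chi_U+\bar\chi_V$. A move changes $\alpha_i$ and $\beta_i$ only within distance $s/\Lambda$ of $u$ or $v$. So it changes $Z^\circ$ by at most $C/\Lambda$. By \eqref{e:exchange}, Lemma \ref{l:smooth} applies with $\rho=C/\Lambda$.
\end{proof}

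\subsection{Proof of Proposition \ref{p:key}}

Let $s_0$ and $s_1$ be the smallest and largest scales. For an interval $Q$ of length $s_0$, put $\Phi(Q)=\varphi_{\min Q}$. For an interval of length $4s$, where $s$ is a scale, put
\[
\Phi(Q)=\max\{\Phi(Q^-),\Phi(Q^+)\},\qquad Y_Q=\Phi(Q^+)-\Phi(Q^-).
\]
Thus $\Phi(Q)$ is the maximum of $\varphi_t$ over a deterministic subset of $Q$.

Independently of the weights, choose an interval $Q_{s_1}\subseteq\ii{1,n}$ of length $4s_1$ uniformly. Given $Q_s$, let $Q_{s/4}$ be $Q_s^-$ or $Q_s^+$ with equal probability. At scale $s$, also choose $u$ and $v$ independently and uniformly in the second and fourth quarters of $Q_s$. From here on $\bP$ and $\bE$ include these choices. Each of $u,v$ takes any given value with probability at most $1/(n-4s_1)$. So Lemmas \ref{l:except} and \ref{l:drift} give
\begin{equation}\label{e:three}
\bE\chi_u\le C\delta_s,\qquad \bE|Z_{Q_s}|\le C\delta_s,\qquad \bP(\sqrt n<L_u<\infty)\ge\varepsilon-Cn^{-3/4}.
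\end{equation}

Let $y_s=\bE|Y_{Q_s}|$. The identity $\max\{a,a'\}=(a+a')/2+|a-a'|/2$ shows that
\[
\bE\Phi(Q_s)=\bE\Phi(Q_{s/4})+y_s/2.
\]
Since $\Phi\le0$, telescoping and Lemma \ref{l:range} yield
\begin{equation}\label{e:budget}
\sum_sy_s\le2(\log N+1).
\end{equation}

We now bound $y_s$ from below. By \eqref{e:sumdelta}, at least half of the scales satisfy
\[
\delta_s\le\delta_*:=C\log\log n/\log n.
\]
By \eqref{e:range}, $\delta_*\le C\varepsilon_*$. So we may assume that $\varepsilon$ exceeds a large constant multiple of $\delta_*$. Fix one of these scales and write $Y=Y_{Q_s}$.

On $\cG$ at least half of the fourth quarter is unsaturated. Hence \eqref{e:local}, \eqref{e:three} and \eqref{e:good} imply
\[
\bP(F_{u\to v}=1,\ L_u<\infty)\ge\tfrac12(\varepsilon-C\delta_s)\ge\varepsilon/4 .
\]
Set $\kappa=\varepsilon/16$ and $A=1+y_s/\kappa$. By Lemma \ref{l:slope} and Markov's inequality, the event
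\[
\mathcal A=\big\{F_{u\to v}=1,\ \min_tg_t^u\ge\kappa,\ |Y|\le A-1\big\}
\]
has $\bP(\mathcal A)\ge\varepsilon/4-2\kappa=\varepsilon/8$.

By Lemma \ref{l:slope} again, an allowed move from $u$ to $v$ leaves $\Phi(Q_s^-)$ unchanged and lowers $\Phi(Q_s^+)$ by at least $\min_tg_t^u$. So the move never increases $g=\psi(Y/A)$, and on $\mathcal A$ it lowers $g$ by at least $\kappa/A$. Now \eqref{e:exchange} and \eqref{e:three} give
\[
\frac{\varepsilon}{8}\cdot\frac{\kappa}{A}\le\bE[Z_{Q_s}g]\le C\delta_*.
\]
Since $\kappa A\le1+y_s$, we obtain $1+y_s\ge c\varepsilon^3/\delta_*$.

This holds for at least $c\log n$ scales. Summing over them, and using \eqref{e:budget} and $\log n\le\log N$, we find
\[
\frac{\varepsilon^3\log n}{\delta_*}\le C\log N .
\]
This is the required bound $\varepsilon\le C\varepsilon_*$. \qed

\section{Optimality of the volume bound}\label{s:opt}

We build long graphs across which the maximal weight has fluctuations of order one. Two copies then give disjoint routes of nearly equal weight. There are no defects in this section.

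\subsection{Maxima over a tree}

Say that a random variable $X$ is \emph{$\lambda$-sharp} if for some $m\in\R$,
\[
\P(X\ge m)\ge1/16,\qquad\P(X\ge m+t)\le e^{-\lambda t}\quad(t\ge0).
\]
Then $X\in[m,m+\lambda^{-1}\log32]$ with probability at least $1/32$. Divide this interval into pieces of length at most $\kappa$. For an independent copy $X'$ we get
\begin{equation}\label{e:close}
\P(|X-X'|\le\kappa)\ge c(\lambda,\kappa)>0.
\end{equation}

Say that $\omega$ is \emph{$\lambda$-tame} if
\[
\E e^{2\lambda\max\{\omega,0\}}\le1.001,
\qquad
e^{-\lambda A}\P(\omega\ge-A)\ge0.999\ \text{ for some }A\ge0.
\]
Both properties are preserved when $\lambda$ is decreased. A fixed variable whose positive part has an exponential moment is $\lambda$-tame for small $\lambda$.

For $0\le h'<h$, let $\mathcal T(h,h')$ be the rooted tree with $h$ generations, the root being the first, in which vertices of the first $h'$ generations have two children and all other non-leaf vertices have one. It has $2^{h'}$ leaves.

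\begin{lemma}\label{l:fan}
For every $\lambda_0>0$ there is $C_0$ with the following property. Let $L\ge2$, $\lambda\in[\lambda_0/4,\lambda_0]$ and $h\ge C_0L\log L$. Let $X$ be $\lambda$-sharp and let $\omega_1,\dots,\omega_h$ be $\lambda_0$-tame. Put an independent copy of $\omega_j$ at each vertex of generation $j$ of $\mathcal T(h,h')$, and add two independent copies of $X$ at each leaf. Then, for some $h'<h$, the maximal total weight from the root to a leaf is $\lambda(1-1/L)$-sharp.
\end{lemma}

\begin{proof}
Assume $m=0$. Let $S$ be the sum of two independent copies of $X$, and take $S$ and the $\omega_j$ independent. Put
\[
\lambda'=\lambda(1-1/L),\qquad\lambda_+=\lambda(1-1/(2L)),\qquad\lambda_-=\lambda'(1-1/L).
\]
We have $\P(S\ge0)\ge2^{-8}$. Since $X$ is dominated by an exponential variable of rate $\lambda$, we also have $\E e^{\lambda_+S}\le4L^2$. For $0\le j\le h$ let
\[
Y_j=\omega_{j+1}+\dots+\omega_h+S,\qquad b_j=\sup_te^{\lambda't}\P(Y_j\ge t).
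\]
Tameness gives $b_{j-1}\ge0.999\,b_j$. The supremum defining $b_0$ is attained, say at $t_*$, because the function is upper semicontinuous and vanishes at $\pm\infty$. Let $p=\P(Y_0\ge t_*)$.

We first show that $p\ge2^{1-h}$. Write $b_0=e^{\lambda'w}$ and $t_*=w+r$, so that $p=e^{-\lambda'r}$ and $r\ge0$. Let
\[
f(a)=a^{-1}\sum_{j=1}^h\log\E e^{a\omega_j}.
\]
Then $a^2f'(a)$ is the sum of the relative entropies of the exponentially tilted laws of the $\omega_j$. For $a\le\lambda_0$, Jensen's inequality bounds each of these by
\[
\log\frac{\E e^{2a\omega_j}}{(\E e^{a\omega_j})^2}\le\log\frac{1.001}{0.999^2}\le\frac1{256}.
\]
As $\lambda_-\ge\lambda/4$ and $\lambda_+-\lambda_-\le2\lambda/L$, it follows that
\[
\lambda_+\big(f(\lambda_+)-f(\lambda_-)\big)\le h/(8L).
\]
The variable $Y_0-w$ is dominated by an exponential variable of rate $\lambda'$. Hence
\[
2^{-8}e^{\lambda_-f(\lambda_-)}\le\E e^{\lambda_-Y_0}\le Le^{\lambda_-w},
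\]
and so $w\ge f(\lambda_-)-C\log L$, where $C$ may depend on $\lambda_0$. Markov's inequality gives
\[
e^{-\lambda'r}=p\le4L^2e^{\lambda_+(f(\lambda_+)-w-r)}.
\]
Combining these bounds, $\lambda r/(2L)\le C\log L+h/(8L)$. Thus $\lambda r\le CL\log L+h/4$, which gives $p\ge2^{1-h}$ when $C_0$ is large.

We can therefore choose $h'<h$ with $1/2<2^{h'}p\le1$. By the definition of $t_*$, the maximal weight is at least $t_*+t$ with probability at most $2^{h'}pe^{-\lambda't}\le e^{-\lambda't}$.

Let $Z$ be the number of leaves with total weight at least $t_*$, so that $1/2<\E Z\le1$. For $1\le j\le h'$, there are $2^{2h'-j}$ ordered pairs of distinct leaves with exactly $j$ common ancestors. Condition on the weights of those ancestors. The probability that both leaves are counted is then seen to be at most
\[
(b_je^{-\lambda't_*})^2\prod_{i\le j}\E e^{2\lambda'\omega_i}\le p^2\left(\frac{1.001}{0.999^2}\right)^j\le p^2(3/2)^j .
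\]
So $\E Z^2\le1+\sum_{j\ge1}(3/4)^j=4$, and $\P(Z\ge1)\ge(\E Z)^2/\E Z^2\ge1/16$.
\end{proof}

\subsection{Finite graphs}

A \emph{network} is a finite undirected graph with an entry vertex and an exit vertex. Its \emph{value} is the maximal weight of a path between them. Networks are joined in series by an edge from the exit of one to the entry of the next.

Given a network $H$, form a new one as follows. Take two copies of $\mathcal T(h,h')$, whose roots are the new entry and exit. Join each leaf to its twin through two new copies of $H$ in series. A self-avoiding path between the roots must descend to a leaf, cross its two copies of $H$, and ascend the twin branch. Indeed, the part lying between a tree vertex and its twin is attached to the rest only at these two vertices. So the new value is the maximum in Lemma \ref{l:fan}, with each $\omega_j$ the sum of two vertex weights.

\begin{proposition}\label{p:network}
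For either weight law there is $\lambda_0>0$ with the following property. For each integer $L\ge2$ there is a network $H_L$ whose value is $(\lambda_0/4)$-sharp and which has at most $\exp(CL^2\log L)$ vertices. Each path from entry to exit has between $2^L$ and $C3^L$ vertices. Degrees are at most three, and at most two at the entry and exit.
\end{proposition}

\begin{proof}
Choose $\lambda_0$ so small that the sum of two weights is $\lambda_0$-tame and a single weight is $\lambda_0$-sharp. For the latter, take $m=0$ in (L). In (F) take $m$ to be a median and $\lambda_0|m|\le\log2$.

Start from a single vertex and apply the construction $L$ times, with $h=\lceil C_0L\log L\rceil$ and with $h'$ given by Lemma \ref{l:fan}. The sharpness parameter stays at least $\lambda_0(1-1/L)^L\ge\lambda_0/4$. Each step multiplies the number of vertices by at most $L^{CL}$, and changes the number $\ell$ of vertices on a crossing path to $2\ell+2h$.
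\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Take two copies of $H_L$, with values $X,X'$. Join $x$ to the entry of the first and $y$ to the entry of the second. Join both exits to $z$, and join $x$ to $y$. We may take $L\ge c\sqrt{\log N/\log\log N}$.

Choose $\kappa\in(0,1/2]$ and an interval $J\subset(\kappa,\infty)$ of length $1/2$ with $\P(|\zeta_x|\in J)>0$. By \eqref{e:close}, with probability at least $c$ we have $|X-X'|\le\kappa$ and $|\zeta_x|,|\zeta_y|\in J$. On this event, using the edge $xy$ costs more than it can gain. Each geodesic therefore crosses its own copy of $H_L$. So $D(x,y;z)>2^L$ and $|T_{x,z}-T_{y,z}|\le1$.

For (L), delete the edge $xy$ and orient all other edges towards $z$.
\end{proof}

\subsection{An infinite graph without coalescence}

\begin{proof}[Proof of Theorem \ref{t:growth}(ii)]
Weights now lie in $[-2,-1]$. For $j\ge1$, let $H_j^*$ consist of two copies of $\mathcal T(8,7)$, with each of the $128$ pairs of twin leaves joined through a copy of $H_{j+1}$. Note that $(15/16)^{128}<0.0003$. So after subtracting a constant, the value $X_j^*$ of $H_j^*$ satisfies
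\[
\P(X_j^*\ge-32)\ge0.9997,\qquad\P(X_j^*\ge t)\le128e^{-\lambda_0t/4}\quad(t\ge0).
\]
Let $\omega_j$ be $X_j^*$ plus one independent vertex weight. There is $\lambda_1\in(0,\lambda_0/4]$ such that every $\omega_j$ is $\lambda_1$-tame.

Take an infinite binary tree. Replace each vertex of generation $j$ by a copy of $H_j^*$, and join its exit to the entries of its two children. Take two copies of the result. Join a vertex $x$ to the entry of the first root and a vertex $y$ to the entry of the second, and join $x$ to $y$. Call this graph the \emph{core}.

For each $k\ge k_0$, with $k_0$ large, apply Lemma \ref{l:fan} with both parameters $\lambda_0,\lambda$ equal to $\lambda_1$, with $L=2$ and $h=k$, and with $X$ the value of $H_{2k}$. This gives a number $h'$. In each half of the core, choose a subtree of the binary tree isomorphic to $\mathcal T(k,h')$, with the same root. Join the exit of each of its leaves, through two copies of $H_{2k}$ in series, to the corresponding leaf of a new copy of $\mathcal T(k,h')$ made of ordinary vertices. Finally join the two new roots to a new vertex $z_k$. Call the added part the $k$th \emph{attachment}. The resulting graph has degrees at most five.

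Generation $k$ and the $k$th attachment are at distance at least $2^{k-1}$ from $x$. The generations and attachments up to $k$ contain at most $\exp(Ck^2\log k)$ vertices. This proves the growth bound.

The attachments create no shortcuts. A path that leaves the core through the $k$th attachment and returns to it must cross a copy of $H_{2k}$, so this excursion has passage time at least $4^k$. Its endpoints are joined inside the core in time at most $C3^k$, which is smaller when $k_0$ is large. Hence a geodesic never returns to the core after leaving it.

It follows that a geodesic from $x$ or $y$ to $z_k$, after possibly using the edge $xy$, descends one of the two chosen subtrees and then crosses the $k$th attachment. Let $X_k$ and $X_k'$ be the best weights of these two kinds of route, not counting $x,y,z_k$. They are i.i.d. They are $(\lambda_1/2)$-sharp by Lemma \ref{l:fan}, since adding a constant does not affect sharpness. By \eqref{e:close}, $\P(|X_k-X'_k|\le1/2)\ge c$ for all $k\ge k_0$.

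Using the edge $xy$ costs at least one. So on this event each geodesic stays in its own half, and the two meet only at $z_k$.
\end{proof}

\end{document}
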